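\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\ep}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\Diff}{Diff}

\begin{document}
\title[Asymptotic tuples and cohomology]{Asymptotic tuples and the cohomological equation in positive entropy systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is shown that a smooth diffeomorphism or flow with positive topological entropy has infinite-dimensional smooth cohomology, with coefficients in any vector bundle, and that the smooth conjugacy class of such a diffeomorphism has infinite codimension. It is also proved that, in every dimension, cohomology-free systems and globally hypoelliptic vector fields have polynomial orbit complexity, and hence zero entropy. The obstructions come from tuples of orbit segments which are exponentially close at both ends. Such tuples exist in every finite-dimensional Lipschitz system with positive entropy, although two-sided asymptotic pairs need not.
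\end{abstract}

\maketitle

\section{Introduction}

In this paper a \emph{system} $(X,T)$ is a continuous action $(T^t)$ of $\Z$ or $\R$ on a compact metric space $(X,d)$. Its entropy $h$ is the topological entropy of $T=T^1$. Two points $x,y$ lie in the same stable set if $d(T^tx,T^ty)\to0$ as $t\to+\infty$, and in the same unstable set if this happens as $t\to-\infty$. When both hold, $(x,y)$ is a \emph{two-sided asymptotic pair}.

A good deal of hyperbolic behavior is forced by positive entropy alone. It implies Li-Yorke chaos \cite{BGKM}, mean Li-Yorke chaos \cite{D}, and the existence of non-trivial stable sets \cite{BHR}. Huang, Li and Ye \cite{HLY} proved that the closures of the stable and unstable sets of a typical point share a mean Li-Yorke scrambled Cantor set. See \cite{GL,Liu} for later developments. The closures cannot be removed, since Lind and Schmidt \cite[Example 3.4]{LS} found a toral automorphism with positive entropy and no non-diagonal two-sided asymptotic pair. Periodic points may be absent too, since Herman \cite{He81} constructed a minimal diffeomorphism with positive entropy.

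These missing objects are the ones used in the study of the \emph{cohomological equation}
\begin{equation}\label{eq-coh}
u\circ T-u=\varphi\qquad\text{or}\qquad Zu=\varphi,
\end{equation}
where $Z$ is the generator of a flow. In hyperbolic and partially hyperbolic systems, obstructions to solving \eqref{eq-coh} are obtained by summing $\varphi$ over periodic orbits \cite{Liv}, or over closed cycles of stable and unstable pairs \cite{KK}. It is natural to ask whether positive entropy by itself produces obstructions.

The extreme case of this question is classical. By a \emph{smooth system} we mean a $C^\infty$ diffeomorphism or flow on a closed connected Riemannian manifold $M$ of dimension $m\geq1$. It is \emph{cohomology-free} if for every $\varphi\in C^\infty(M)$ equation \eqref{eq-coh} has a smooth solution after a constant is subtracted from $\varphi$. A vector field $Z$ is \emph{globally hypoelliptic} if a distribution $u$ is smooth whenever $Zu$ is. Greenfield and Wallach \cite{GW} and Katok (see \cite{K01}) conjectured that Diophantine translations of tori are the only examples, up to smooth conjugacy. Herman \cite{He78} raised the corresponding question for diffeomorphisms whose smooth conjugacy class has finite codimension.

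Building on \cite{RH}, the conjectures of Greenfield--Wallach and Katok were proved for flows in dimension three \cite{F,Ko,M}. They were proved for homogeneous flows in \cite{FFR}. For general systems in higher dimensions we know of no earlier proof that the entropy must vanish. Katok's periodic points \cite{K80} are not available there. Cohomology-free systems are minimal and uniquely ergodic, but a homeomorphism of a manifold can have both properties and positive entropy \cite{BCL}.

Our purpose is to answer the entropy question in all dimensions. We begin with a finite-time substitute for two-sided asymptotic tuples. Call a metric space \emph{finite-dimensional, with exponent $D>0$,} if there is $C_0$ such that for every $0<\delta\le1$ it is a union of at most $C_0\delta^{-D}$ sets of diameter at most $\delta$. Call a system \emph{Lipschitz} if there are $\lambda,v>0$ with
\begin{equation}\label{eq-lip}
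d(T^tx,T^ty)\le e^{\lambda|t|}d(x,y)\quad\text{and}\quad d(T^tx,x)\le v|t|
\end{equation}
for all $x,y,t$. A smooth system is Lipschitz, and one can take $D=m$. Time intervals are always understood inside the acting group.

\begin{thm}\label{thm-1}
Let $(X,T)$ be a Lipschitz system with entropy $h>0$, where $X$ is finite-dimensional with exponent $D$. Let $0<c<h/(2D)$, $K\ge2$, $\theta>0$ and $0<\tau\le1$. Then for arbitrarily large $n\in\N$ there are points $y_1,\dots,y_K\in X$ and integers $k_1,\dots,k_K\in[0,n]$ such that for all $a,b\in\{1,\dots,K\}$,
\begin{enumerate}
\item $d(y_a,y_b)\le e^{-cn}$ and $d(T^ny_a,T^ny_b)\le e^{-cn}$;
\item $d(T^{k_a}y_a,T^ty_b)>e^{-\theta n}$ for every $t\in[0,n]$, unless $b=a$ and $|t-k_a|<\tau$.
\end{enumerate}
\end{thm}

What matters for the applications is that $c$ does not depend on $K$ or $\theta$.

A \emph{linear extension} of a smooth system is a smooth real vector bundle $E\to M$ of positive rank, with a Euclidean metric and a smooth cocycle of isomorphisms $A^t(x)\colon E_x\to E_{T^tx}$. Fix $\beta\ge0$ such that $\|A^t(x)^{\pm1}\|\le Ce^{\beta t}$ for some $C$ and all $x\in M$, $t\ge0$. For a section $u$ put
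\[
Lu(x)=A^1(x)^{-1}u(Tx)-u(x)\qquad\text{or}\qquad
Lu(x)=\frac{d}{dt}\Big|_{t=0}A^t(x)^{-1}u(T^tx)
\]
in discrete and continuous time respectively. The trivial extension gives \eqref{eq-coh}, with $\beta=0$. The derivative cocycle gives the linearized conjugacy equation. Our main results are as follows.

\begin{thm}\label{thm-2}
Let $(M,T)$ be a smooth system with entropy $h>0$, let $(E,A)$ be a linear extension, and let $s>4m\beta/h$. Then for every finite-dimensional subspace $F\subset C^\infty(M,E)$, the set
\[
\{\varphi\in C^\infty(M,E):\ \varphi=\psi+Lu\ \text{ for some }\psi\in F,\ u\in C^s(M,E)\}
\]
is meager in $C^\infty(M,E)$. In particular $L(C^\infty(M,E))$ has infinite codimension.
\end{thm}

For equation \eqref{eq-coh} every H\"older exponent $s>0$ is allowed. The theorem shows in particular that cohomology-free systems have zero entropy. For them much more is true.

\begin{thm}\label{thm-3}
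Let $(M,T)$ be a cohomology-free smooth system. Then there is $\kappa>0$ such that for all large $n$, every $(n,1/n)$-separated subset of $M$ has at most $n^\kappa$ points. Moreover,
\[
\lim_{n\to\infty}\frac1n\log\max_{x\in M}\|D_xT^n\|=0 .
\]
\end{thm}

A globally hypoelliptic vector field on a closed connected orientable manifold is cohomology-free (\cite{GW,CC}, see also \cite{F}). So Theorem \ref{thm-3} applies to all such vector fields.

There is also a non-linear statement.

\begin{thm}\label{thm-4}
Let $T\in\Diff^\infty(M)$ have positive entropy. Then there is $s\in\N$ with the following property. If $\mathcal F$ is a set of $C^1$ diffeomorphisms which is finite-dimensional in the uniform metric, then
\[
\{P\circ H^{-1}\circ T\circ H:\ P\in\mathcal F,\ H\in\Diff^s(M)\}\cap\Diff^\infty(M)
\]
is meager in $\Diff^\infty(M)$.
\end{thm}

If $T$ is a Diophantine translation and $\mathcal F$ is the group of translations, the same set contains a neighborhood of $T$, by the theorem of Arnold and Moser (see \cite{He79}). Thus no such local normal form exists in positive entropy.

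The functionals used below are finite-time versions of those of Liv\v{s}ic \cite{Liv} and of Katok and Kononenko \cite{KK}. The first step in the proof of Theorem \ref{thm-1} is a topological form of the principle that typical names have no long early repetitions, as in Ornstein and Weiss \cite{OW}.

\section{Preliminaries}

For a system $(X,T)$ and $t\ge0$ let
\[
d_t(x,y)=\max_{\sigma\in[0,t]}d(T^\sigma x,T^\sigma y).
\]
A set is \emph{$(t,\ep)$-separated} if $d_t(x,y)>\ep$ for any two of its points $x\neq y$. Let $\sep(t,\ep)$ be the largest cardinality of such a set. Let $\cov(t,\ep)$ be the least number of sets of $d_t$-diameter at most $\ep$ which cover $X$. The function $\cov(t,\ep)$ is non-decreasing and submultiplicative in $t$. So the limit
\[
h(\ep)=\lim_{t\to\infty}\frac1t\log\cov(t,\ep)
\]
exists, and it increases to $h$ as $\ep$ decreases to $0$ (see \cite[Chapter 7]{W}).

\begin{lem}\label{lem-ent}
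A Lipschitz system on a finite-dimensional space has finite entropy $h$. For every $\gamma>0$ there are $\ep,C_1>0$ such that
\[
\sep(t,\ep)\ge e^{(h-\gamma)t}\ \text{ for all large }t,\qquad
\cov(t,\ep/2)\le C_1e^{(h+\gamma)t}\ \text{ for all }t\ge0 .
\]
\end{lem}

\begin{proof}
By \eqref{eq-lip}, $\cov(t,\ep)\le C_0(\ep e^{-\lambda t})^{-D}$ for $\ep\le1$. Hence $h\le D\lambda$. Choose $\ep$ with $h(2\ep)>h-\gamma$. The two estimates follow from $\sep(t,\ep)\ge\cov(t,2\ep)$ and $h(\ep/2)\le h$.
\end{proof}

On $M$ we fix a finite atlas, with trivializations of $E$, such that every sufficiently small ball lies in a compact convex part of a chart. For $s=j+\alpha$, where $j\geq0$ is an integer and $0<\alpha\le1$, let $\|\cdot\|_s$ be the $C^{j,\alpha}$ norm. For sections, $C^s(M,E)$ denotes the corresponding space. If $P$ is the Taylor polynomial of $u$ at $x$ of degree $j$, then
\begin{equation}\label{eq-taylor}
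|u(y)-P(y)|\le C\|u\|_s\,d(x,y)^s
\end{equation}
for $y$ near $x$. For $z\in M$ and small $\rho>0$ we fix a smooth function $\chi_{z,\rho}\colon M\to[0,1]$ which is supported in $B(z,\rho)$, equals $1$ on $B(z,\rho/2)$, and satisfies
\[
\|\chi_{z,\rho}\|_r\le C_r\rho^{-r}\qquad(r\in\N).
\]

Given a linear extension and a continuous section $\varphi$, put
\[
S_t\varphi(x)=\sum_{k=0}^{t-1}A^k(x)^{-1}\varphi(T^kx)\qquad\text{or}\qquad
S_t\varphi(x)=\int_0^tA^\sigma(x)^{-1}\varphi(T^\sigma x)\,d\sigma .
\]
The equation $Lu=\varphi$ is equivalent to
\begin{equation}\label{eq-tel}
S_t\varphi(x)=A^t(x)^{-1}u(T^tx)-u(x)\qquad(x\in M,\ t\ge0).
\end{equation}
For flows and non-differentiable $u$ we take \eqref{eq-tel} as its definition. Note that $A^t$ is trivial in the scalar case \eqref{eq-coh}.

The next lemma is standard (see \cite{K01,F}). We recall the short proof.

\begin{lem}\label{lem-cf}
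A cohomology-free system preserves a probability measure $\mu$ with a smooth positive density. There are $r\in\N$ and $C>0$ such that for every $\varphi\in C^\infty(M)$ one can find $u\in C^\infty(M)$ with $\|u\|_1\le C\|\varphi\|_r$ and
\begin{equation}\label{eq-cf}
S_t\varphi(x)=t\int\varphi\,d\mu+u(T^tx)-u(x)\qquad(x\in M,\ t\ge0).
\end{equation}
In particular the system is uniquely ergodic.
\end{lem}

\begin{proof}
Write the logarithm of the Jacobian of $T$, or the divergence of $Z$, as $a+Lu_0$ with $a\in\R$. Pulling back by $T^t$ multiplies the measure $e^{-u_0}\,\mathrm{vol}$ by $e^{at}$. Its total mass is preserved, so $a=0$. Normalizing gives $\mu$.

The map $(a,u)\mapsto a+Lu$ from $\R\times C^\infty(M)$ onto $C^\infty(M)$ is open, by the open mapping theorem for Fr\'echet spaces. This gives $r$ and $C$. If $\varphi=a+Lu$, then integration gives $a=\int\varphi\,d\mu$, and \eqref{eq-cf} follows from \eqref{eq-tel}.
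\end{proof}

\section{Proofs of the main results}

We first construct the tuples, and then derive the other three theorems. At the end we indicate what remains true without invertibility. The letter $C$ denotes positive constants which may change from line to line. They never depend on the length $n$ of the orbit segments, or on the points chosen.

\subsection{Almost two-sided asymptotic tuples in positive entropy systems}

\begin{proof}[Proof of Theorem \ref{thm-1}]
Fix an integer $q\ge2\lambda/\theta$. Put $\gamma=h/(4q)$, and take $\ep,C_1$ from Lemma \ref{lem-ent}. Let $w$ be a large integer and set
\[
n=qw,\qquad N=n+w,\qquad \rho=e^{-2\lambda w}\ge e^{-\theta n}.
\]
Let $\Gamma=\{0,1,\dots,n\}$ in discrete time, and $\Gamma=[0,n]\cap w^{-3}\Z$ in continuous time. In both cases $|\Gamma|\le qw^4+1$.

Suppose that $t,t'\in[0,n]$, and that $\bar t,\bar t'\in\Gamma$ are within $w^{-3}$ of $t,t'$ respectively. By \eqref{eq-lip}, for large $w$,
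\begin{equation}\label{eq-round}
d(T^tx,T^{t'}y)\le\rho\quad\Longrightarrow\quad
d_w(T^{\bar t}x,T^{\bar t'}y)\le e^{\lambda w}\rho+2vw^{-3}\le w^{-2}.
\end{equation}
Choose an $(N,\ep)$-separated set $Y$ with $|Y|\ge e^{(h-\gamma)N}$.

\smallskip
\noindent\emph{Step 1: removing close returns.}
Fix $t,t'\in\Gamma$ with $p:=t'-t\ge\tau$, and let
\[
Y(t,t')=\{y\in Y:\ d_w(T^ty,T^{t'}y)\le w^{-2}\}.
\]
For $\sigma\in[t',t'+w]$ let $j\geq0$ be the least integer with $\sigma-jp\le t'$. Then $\sigma-jp\geq0$ and $j\le w/\tau+1$. For $y\in Y(t,t')$, applying the defining inequality $j$ times gives
\[
d(T^\sigma y,T^{\sigma-jp}y)\le(w/\tau+1)w^{-2}\le\ep/4 .
\]
Suppose that the orbits of $y,y'\in Y(t,t')$ stay within $\ep/2$ of each other during $[0,t']$ and during $[t'+w,N]$. By the last estimate they stay within $\ep$ during $[t',t'+w]$. Hence $y=y'$. It follows that
\[
|Y(t,t')|\le\cov(t',\ep/2)\cov(n-t',\ep/2)\le C_1^2e^{(h+\gamma)n}.
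\]
On the other hand,
\[
(h-\gamma)N-(h+\gamma)n=\big(h-(2q+1)\gamma\big)w\ge hw/4 .
\]
There are only polynomially many pairs $(t,t')$. So for large $w$, the set $Y_1$ of points of $Y$ which lie in no $Y(t,t')$ has at least $e^{hn}$ elements. Rounding $t$ down and $t'$ up in \eqref{eq-round}, we get
\begin{equation}\label{eq-noreturn}
d(T^ty,T^{t'}y)>\rho\qquad(y\in Y_1,\ \ t,t'\in[0,n],\ \ t'-t\ge\tau).
\end{equation}

\smallskip
\noindent\emph{Step 2: fixing the two ends.}
Partition $X$ into at most $C_0e^{Dcn}$ sets of diameter at most $e^{-cn}$. Sort the points $y\in Y_1$ according to the atoms containing $y$ and $T^ny$. Some class $Y_2$ satisfies
\[
|Y_2|\ge C_0^{-2}e^{(h-2Dc)n}.
\]
Any $K$ points of $Y_2$ have property (1).

\smallskip
\noindent\emph{Step 3: separating the segments.}
Choose $y_1,\dots,y_K$ independently and uniformly from $Y_2$. Call an index $a$ \emph{bad} if for each $i\in\{0,\dots,q\}$ there are $b_i\ne a$ and $t_i\in[0,n]$ with
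\[
d(T^{iw}y_a,T^{t_i}y_{b_i})\le\rho .
\]
In that case \eqref{eq-round} gives $\bar t_i\in\Gamma$ with $d_w(T^{iw}y_a,T^{\bar t_i}y_{b_i})\le w^{-2}$.

The intervals $[iw,(i+1)w]$ cover $[0,N]$, and $2w^{-2}\le\ep$. So once the points $y_b$ with $b\ne a$ are fixed, the list $(b_i,\bar t_i)_{0\le i\le q}$ determines $y_a$. The probability that some index is bad is therefore at most
\[
\frac{K(K|\Gamma|)^{q+1}}{|Y_2|}.
\]
The numerator is polynomial in $w$, while the denominator grows exponentially because $2Dc<h$. Hence for large $w$ some choice has no bad index.

For this choice, each $a$ has a time $k_a\in\{0,w,\dots,qw\}$ such that $d(T^{k_a}y_a,T^ty_b)>\rho$ for all $b\ne a$ and $t\in[0,n]$. Together with \eqref{eq-noreturn}, this proves (2).
\end{proof}

\subsection{Proofs of Theorems \ref{thm-2} and \ref{thm-3}}
The weights $A^t$ may grow exponentially. We compensate for this by combining many orbit segments so that their end contributions cancel to high order.

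\begin{pro}\label{pro-key}
Under the assumptions of Theorem \ref{thm-2}, let $F\subset C^\infty(M,E)$ be a finite-dimensional subspace, $r\in\N$ and $\ep>0$. Then there are a continuous linear functional $\Theta$ on $C^0(M,E)$ and a section $\varphi_*\in C^\infty(M,E)$ such that
\begin{enumerate}
\item $\Theta$ vanishes on $F$;
\item $|\Theta(\varphi)|\le\ep\|u\|_s$ whenever $u\in C^s(M,E)$ and $Lu=\varphi$ is continuous;
\item $\|\varphi_*\|_r\le1$ and $\Theta(\varphi_*)=1$.
\end{enumerate}
\end{pro}

\begin{proof}
Choose $0<c<h/(2m)$ with $cs>2\beta$, and then $\theta>0$ with
\begin{equation}\label{eq-exp}
2\beta+(r+1)\theta<cs .
\end{equation}
Let $J$ be the dimension of the space of polynomial maps from $\R^m$ to a fiber of $E$ of degree less than $s$. Put $K=2J+\dim F+1$.

Some finite-dimensional space of smooth sections spans every fiber. So it has a bounded subset $\Sigma$ such that every unit vector in $E$ is a value of a section in $\Sigma$. Choose $\tau\in(0,1]$ so that
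\begin{equation}\label{eq-tau}
|A^t(z)^{-1}\sigma(T^tz)-\sigma(z)|\le\tfrac12\qquad(\sigma\in\Sigma,\ z\in M,\ |t|<\tau).
\end{equation}
In discrete time this concerns only $t=0$. Take a large $n$, points $y_a$ and times $k_a$ from Theorem \ref{thm-1}.

For vectors $\xi_a\in E_{y_a}$ define
\[
\Theta_0(\varphi)=\sum_{a=1}^K\langle\xi_a,S_n\varphi(y_a)\rangle .
\]
If $Lu=\varphi$, then \eqref{eq-tel} gives
\begin{equation}\label{eq-ends}
\Theta_0(\varphi)=\sum_{a=1}^K\langle\xi_a,A^n(y_a)^{-1}u(T^ny_a)\rangle-\sum_{a=1}^K\langle\xi_a,u(y_a)\rangle .
\end{equation}
The points $y_a$ lie in one chart, and so do the points $T^ny_a$. We require each of the two sums in \eqref{eq-ends} to vanish when $u$ is replaced by a polynomial of degree less than $s$ in the relevant chart. We also require $\Theta_0|_F=0$. These are at most $2J+\dim F<K$ homogeneous linear conditions on $(\xi_a)$. So there is a solution with $\max_a|\xi_a|=1$. Expand $u$ at $T^ny_1$ and at $y_1$. By \eqref{eq-taylor} and Theorem \ref{thm-1}(1),
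\begin{equation}\label{eq-upper}
|\Theta_0(Lu)|\le Ce^{(\beta-cs)n}\|u\|_s .
\end{equation}

Now take $a$ with $|\xi_a|=1$. Put
\[
z=T^{k_a}y_a,\qquad \rho=e^{-\theta n},\qquad \zeta=\big(A^{k_a}(y_a)^{-1}\big)^*\xi_a\in E_z .
\]
Then $|\zeta|\ge C^{-1}e^{-\beta n}$. Choose $\sigma\in\Sigma$ with $\sigma(z)=\zeta/|\zeta|$, and let $\varphi_0=\chi_{z,\rho}\,\sigma$. By Theorem \ref{thm-1}(2), only the $a$-th segment meets the support of $\varphi_0$, and it does so only at times $k_a+t$ with $|t|<\tau$. By \eqref{eq-tau}, the contribution to $\Theta_0(\varphi_0)$ at such a time is
\[
\chi_{z,\rho}(T^tz)\,\big\langle\zeta,A^t(z)^{-1}\sigma(T^tz)\big\rangle\ \ge\ \tfrac12|\zeta|\,\chi_{z,\rho}(T^tz).
\]
Moreover $\chi_{z,\rho}(T^tz)=1$ for $|t|<\rho/(2v)$. Hence, in both discrete and continuous time,
\begin{equation}\label{eq-lower}
\Theta_0(\varphi_0)\ge C^{-1}\rho\,e^{-\beta n},\qquad \|\varphi_0\|_r\le C\rho^{-r}.
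\end{equation}

Put $\varphi_*=\varphi_0/\|\varphi_0\|_r$ and $\Theta=\Theta_0/\Theta_0(\varphi_*)$. Then (1) and (3) hold. By \eqref{eq-upper} and \eqref{eq-lower},
\[
|\Theta(Lu)|\le Ce^{(2\beta+(r+1)\theta-cs)n}\|u\|_s .
\]
In view of \eqref{eq-exp}, this gives (2) when $n$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-2}]
For $N\in\N$ let $\mathcal A_N$ be the set of smooth sections of the form $\psi+Lu$ with $\psi\in F$ and $\|u\|_s\le N$. It is enough to show that $\mathcal A_N$ is nowhere dense.

Otherwise its closure contains a set $\{\varphi:\|\varphi-\varphi_1\|_r\le\delta\}$ with $\delta>0$. Apply Proposition \ref{pro-key} with this $r$ and with $\ep=\delta/(3N)$. Then $|\Theta|\le\delta/3$ on $\mathcal A_N$, and hence on its closure. But $\Theta(\varphi_1+\delta\varphi_*)-\Theta(\varphi_1)=\delta$, a contradiction. The last assertion of the theorem follows from the Baire category theorem.
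\end{proof}

When the range of $L$ is closed, the approximate obstructions can be corrected to exact ones of bounded order.

\begin{cor}\label{cor-dist}
Under the assumptions of Theorem \ref{thm-2}, suppose that $R=L(C^\infty(M,E))$ is closed in $C^\infty(M,E)$. Then for some $r\in\N$, the space of $\|\cdot\|_r$-continuous linear functionals on $C^\infty(M,E)$ which vanish on $R$ is infinite-dimensional.
\end{cor}

\begin{proof}
By the open mapping theorem there are $r,C$ such that every $\varphi\in R$ equals $Lu$ for some smooth $u$ with $\|u\|_s\le C\|\varphi\|_r$. Suppose that for this $r$ the space in question has a finite basis $D_1,\dots,D_p$. Choose smooth sections $\psi_j$ with $D_i(\psi_j)=\delta_{ij}$, and let $F$ be their span.

Take $\Theta,\varphi_*$ from Proposition \ref{pro-key}. By the Hahn--Banach theorem, $\Theta|_R$ has an extension $\Theta'$ to $C^\infty(M,E)$ with $|\Theta'(\varphi)|\le C\ep\|\varphi\|_r$. Since $\Theta-\Theta'$ vanishes on $R$ and $\Theta$ vanishes on $F$, we have
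\[
\Theta=\Theta'-\sum_i\Theta'(\psi_i)D_i .
\]
Evaluating at $\varphi_*$ gives $1\le C'\ep$, with $C'$ independent of $\ep$. This is false for small $\ep$.
\end{proof}

\begin{rem}
The threshold for $s$ in Theorem \ref{thm-2} has to grow linearly with $\beta$. Indeed, let $T$ be a toral automorphism satisfying \eqref{eq-lip}, and let $Lu=e^{-\beta}u\circ T-u$. Since $\|u\circ T^k\|_s\le Ce^{\lambda sk}\|u\|_s$, the Neumann series inverts $L$ on $C^s$ whenever $s<\beta/\lambda$.
\end{rem}

\begin{proof}[Proof of Theorem \ref{thm-3}]
Take $\mu$ and $r$ from Lemma \ref{lem-cf}. A cohomology-free flow on the circle preserves a smooth length element, and both assertions are then clear. So in continuous time we assume $m\ge2$.

\smallskip
\noindent\emph{Step 1: a Diophantine estimate.}
Let $x\in M$ and $t>0$. For $\rho\le1$, the $\rho$-neighborhood of the segment $\{T^\sigma x:\sigma\in[0,t]\}$ has volume at most $C(t+1)\rho$. Take $\rho=c_1/(t+1)$ with a small constant $c_1$. Then some ball $B(z,\rho)$ misses the segment. Applying \eqref{eq-cf} to $\chi_{z,\rho}$ gives
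\[
C^{-1}t\rho^m\le t\int\chi_{z,\rho}\,d\mu\le C\rho^{-r}d(x,T^tx).
\]
Therefore
\begin{equation}\label{eq-dioph}
t\le C(t+1)^{m+r}\,d(x,T^tx)\qquad(x\in M,\ t\ge0).
\end{equation}

\smallskip
\noindent\emph{Step 2: the two ends determine the segment.}
Let $n$ be a large integer, $\rho=n^{-(m+r+4)}$ and $\eta=\rho^{r+2}$. We claim that
\begin{equation}\label{eq-claim}
d(x,y)\le\eta\ \text{ and }\ d(T^nx,T^ny)\le\eta\quad\Longrightarrow\quad d_n(x,y)\le1/n .
\end{equation}
For such $x,y$, equation \eqref{eq-cf} gives
\[
|S_n\varphi(x)-S_n\varphi(y)|\le C\eta\|\varphi\|_r\qquad(\varphi\in C^\infty(M)).
\]
Take an integer $0<k<n$ and $\varphi=\chi_{T^kx,\rho}$. Then $S_n\varphi(x)\ge C^{-1}\rho$, while the right-hand side is at most $C\rho^2$. So $S_n\varphi(y)>0$, and there is $t_k\in[0,n]$ with
\[
d(T^kx,T^{t_k}y)\le\rho .
\]
The same holds for $k=0$ and $k=n$, with $t_0=0$ and $t_n=n$. By \eqref{eq-lip},
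\[
d(T^{t_k+1}y,T^{t_{k+1}}y)\le(e^\lambda+1)\rho\qquad(0\le k<n).
\]
The times $t_k+1$ and $t_{k+1}$ differ by at most $n+1$. So \eqref{eq-dioph} yields
\[
|t_{k+1}-t_k-1|\le Cn^{m+r}\rho=Cn^{-4}.
\]
Summing, we get $|t_k-k|\le Cn^{-3}$, and hence $d(T^kx,T^ky)\le Cn^{-3}$ for all integers $k\in[0,n]$. Intermediate times cost at most a factor $e^\lambda$. This proves \eqref{eq-claim}.

Partition $M$ into at most $C\eta^{-m}$ sets of diameter at most $\eta$. By \eqref{eq-claim}, a point $x$ of an $(n,1/n)$-separated set is determined by the atoms containing $x$ and $T^nx$. Thus
\[
\sep(n,1/n)\le C\eta^{-2m}=Cn^{2m(r+2)(m+r+4)},
\]
which is the first assertion.

\smallskip
\noindent\emph{Step 3: the derivative.}
We have shown in particular that $h=0$. Pesin's formula \cite{P} states that the entropy of a $C^2$ diffeomorphism with respect to a smooth invariant measure is the integral of the sum of its positive Lyapunov exponents. Hence no exponent is positive $\mu$-almost everywhere. So for each $\ep>0$ there is $k\in\N$ such that $g(x)=\log\|D_xT^k\|$ satisfies $\int g\,d\mu<\ep k$.

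Cut an orbit segment into pieces of length $k$, and average over the position of the first cut. The chain rule gives
\[
\log\|D_xT^n\|\le\frac1kS_ng(x)+C_k .
\]
By unique ergodicity, $S_ng/n\to\int g\,d\mu$ uniformly. Hence the upper limit in the second assertion is at most $\ep$. Since $\max_x\|D_xT^n\|\geq1$ for every diffeomorphism of a closed manifold, the proof is complete.
\end{proof}

\subsection{Proof of Theorem \ref{thm-4}}
Here a counting argument replaces linear algebra. A perturbation can move the $K$ endpoints independently. A conjugacy can affect them only through its Taylor polynomials at two points.

\begin{proof}
Embed $M$ in some $\R^\nu$, and let $d_\infty$ be the uniform distance between self-maps of $M$. Put $c=h/(4m)$ and $\ell=\lambda+c+3$. Fix an integer $s$ with
\begin{equation}\label{eq-s}
cs>\ell+2\lambda .
\end{equation}
For $B\in\N$ let $\mathcal O_B$ be the set of smooth diffeomorphisms $P\circ H^{-1}\circ T\circ H$ such that $P\in\mathcal F$, $\|H\|_s\le B$, and $P^{\pm1},H^{\pm1}$ are $B$-Lipschitz. We show that each $\mathcal O_B$ is nowhere dense. Suppose instead that $\mathcal O_B$ is dense in the set $\mathcal U$ of smooth diffeomorphisms lying in some $C^r$-open neighborhood of $g_0\in\Diff^\infty(M)$, where $r\ge1$.

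Let $D'$ be an exponent for $\mathcal F$, and put $J=2\nu\binom{m+s-1}{m}$. Fix $K\geq2$ with $K>cs(D'+J)$, and let $\theta=\min(c/2,1/r)$. Take a large $n$, points $y_a$ and times $k_a$ from Theorem \ref{thm-1}, with $\tau=1$. Since $\theta<c$, we have $0<k_a<n$. Set
\[
\eta=e^{-cn},\qquad\delta=e^{-\ell n},\qquad\rho=\frac{e^{-\theta n}}{10B}.
\]

\smallskip
\noindent\emph{Step 1: a family of perturbations.}
Let $(p_i)_{i\in I}$ be a maximal $\rho/4$-separated subset of $M$. The balls $B(p_i,\rho)$ have bounded overlap. Choose vector fields $V_i$ supported in $B(p_i,\rho)$, with $|V_i|\le C$, $\|V_i\|_r\le C\rho^{-r}$, and $|V_i|\ge1/2$ on $B(p_i,\rho/2)$. For $\omega\in\Omega=\{1,\dots,\lfloor e^n\rfloor\}^I$ put
\[
\psi_\omega(x)=\exp_x\Big(\delta\sum_{i\in I}\omega_iV_i(x)\Big).
\]
The vector field in parentheses has $C^r$ norm at most $Ce^{(2-\ell)n}$. So for large $n$, all the maps $g_0\circ\psi_\omega$ belong to $\mathcal U$. By density there are $P_\omega,H_\omega$ as in the definition of $\mathcal O_B$ such that
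\[
d_\infty(P_\omega\circ Q_\omega,\ g_0\circ\psi_\omega)\le\eta^s,\qquad\text{where }Q_\omega=H_\omega^{-1}\circ T\circ H_\omega .
\]
Note that $Q_\omega^{\pm k}$ is $B^2e^{\lambda k}$-Lipschitz for every $k\geq0$.

Cover $\mathcal F$ by at most $C\eta^{-sD'}$ sets of diameter at most $\eta^s$. We obtain $\Omega_1\subset\Omega$ with $|\Omega_1|\ge C^{-1}\eta^{sD'}|\Omega|$, such that the maps $P_\omega$ with $\omega\in\Omega_1$ are within $\eta^s$ of each other. Fix $o\in\Omega_1$ and put $G=P_o^{-1}\circ g_0$. Then $G^{\pm1}$ are $C$-Lipschitz, and
\begin{equation}\label{eq-G}
d_\infty(Q_\omega,\ G\circ\psi_\omega)\le C\eta^s\qquad(\omega\in\Omega_1).
\end{equation}
In particular $d_\infty(Q_\omega,Q_o)\le Ce^n\delta$. Telescoping gives
\begin{equation}\label{eq-follow}
d_\infty(Q_\omega^k,Q_o^k)\le Cne^{(\lambda+1)n}\delta\le\eta\qquad(\omega\in\Omega_1,\ 0\le k\le n).
\end{equation}

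\smallskip
\noindent\emph{Step 2: choosing two perturbations.}
Put $x_a=H_o^{-1}y_a$, so that $Q_o^kx_a=H_o^{-1}T^ky_a$. Choose $i_a\in I$ with $d(p_{i_a},Q_o^{k_a}x_a)\le\rho/4$. By Theorem \ref{thm-1}(2), the points $Q_o^kx_b$ with $0\le k\le n$ and $(b,k)\ne(a,k_a)$ are at distance more than $10\rho$ from $Q_o^{k_a}x_a$. Since $\eta<\rho/4$, \eqref{eq-follow} shows that for all $\omega\in\Omega_1$ and $0\le k\le n$,
\begin{equation}\label{eq-visit}
Q_\omega^{k_a}x_a\in B(p_{i_a},\rho/2),\qquad
Q_\omega^kx_b\notin B(p_{i_a},\rho)\ \text{ if }(b,k)\ne(a,k_a).
\end{equation}
In particular $i_1,\dots,i_K$ are distinct.

By averaging over the other coordinates, we find $\Omega_2\subset\Omega_1$ whose elements agree outside $\{i_1,\dots,i_K\}$, with
\[
|\Omega_2|\ge C^{-1}\eta^{sD'}\lfloor e^n\rfloor^K .
\]
The Taylor coefficients of $H_\omega$ of degree less than $s$, at the two points $x_1$ and $Q_o^nx_1$, form a vector in a fixed bounded subset of $\R^J$. This subset is a union of at most $C\eta^{-sJ}$ sets of diameter at most $\eta^s$. Since $K>cs(D'+J)$, two distinct elements $\omega,\omega'\in\Omega_2$ give vectors in the same set. By \eqref{eq-taylor},
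\begin{equation}\label{eq-H}
d(H_\omega x,H_{\omega'}x)\le C\eta^s\quad\text{if $x$ is within $(B+1)\eta$ of $x_1$ or of $Q_o^nx_1$}.
\end{equation}
Fix $a$ with $\omega_{i_a}\ne\omega'_{i_a}$, and put $\Delta=d(Q_\omega^nx_a,Q_{\omega'}^nx_a)$.

\smallskip
\noindent\emph{Step 3: two estimates of $\Delta$.}
By Theorem \ref{thm-1}(1) and \eqref{eq-follow}, the estimate \eqref{eq-H} applies at $x_a$ and at $Q_{\omega'}^nx_a$. Using it at $x_a$, we get
\[
d(H_\omega Q_\omega^nx_a,\ H_{\omega'}Q_{\omega'}^nx_a)=d(T^nH_\omega x_a,\ T^nH_{\omega'}x_a)\le Ce^{\lambda n}\eta^s .
\]
Using it at $Q_{\omega'}^nx_a$, and then applying $H_\omega^{-1}$, we obtain
\begin{equation}\label{eq-D1}
\Delta\le Ce^{\lambda n}\eta^s .
\end{equation}

Next put $z_k=Q_{\omega'}^kx_a$ and $e_k=d(Q_\omega z_k,Q_{\omega'}z_k)$ for $0\le k<n$, and let $z_n=Q_{\omega'}^nx_a$. If $k\ne k_a$, then $\psi_\omega z_k=\psi_{\omega'}z_k$ by \eqref{eq-visit}. So $e_k\le C\eta^s$ by \eqref{eq-G}. If $k=k_a$, then the tangent vectors defining $\psi_\omega z_k$ and $\psi_{\omega'}z_k$ differ by at least $\delta/2$. Since $\eta^s/\delta\to0$, \eqref{eq-G} gives $e_{k_a}\ge C^{-1}\delta$.

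The points $Q_\omega^{n-k}z_k$, $0\le k\le n$, form a chain from $Q_\omega^nx_a$ to $Q_{\omega'}^nx_a$. The step from index $k$ to index $k+1$ has length between $B^{-2}e^{-\lambda n}e_k$ and $B^2e^{\lambda n}e_k$. Therefore
\begin{equation}\label{eq-D2}
\Delta\ge C^{-1}e^{-\lambda n}\delta-Cne^{\lambda n}\eta^s .
\end{equation}
From \eqref{eq-D1} and \eqref{eq-D2} we get $e^{(cs-\ell-2\lambda)n}\le Cn$. For large $n$ this contradicts \eqref{eq-s}.
\end{proof}

\subsection{Non-invertible case}
In discrete time, the proofs of Theorems \ref{thm-1} and \ref{thm-2} use only forward iterates of $T$, and they never differentiate $T$ or $A$. So they also give the following.

\begin{thm}
Theorem \ref{thm-1} holds for every Lipschitz self-map with positive entropy of a finite-dimensional compact metric space. The meagerness assertion of Theorem \ref{thm-2} holds for every Lipschitz self-map of $M$ with positive entropy and every continuous cocycle of linear isomorphisms over it.
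\end{thm}

\section{Final remarks}

Some regularity of the solution is needed for results of this kind. In the setting of metric spaces, H\"older continuity is enough, and continuity is not. The example below is a nested block construction in the tradition of Grillenberger \cite{Gr}.

\begin{thm}
Consider Lipschitz $\Z$-systems $(X,T)$ with positive entropy on finite-dimensional spaces.
\begin{enumerate}
\item In every such system, a generic Lipschitz function is not of the form $a+u\circ T-u$ with $a\in\R$ and $u$ H\"older continuous.
\item There is such a system in which every Lipschitz function has this form with $u$ continuous.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Fix $\alpha\in(0,1]$, and apply Theorem \ref{thm-1} with $K=2$ and $\theta<\alpha c$. Put $\rho=e^{-\theta n}$ and
\[
\Theta(\varphi)=\rho^{-1}\big(S_n\varphi(y_1)-S_n\varphi(y_2)\big).
\]
Then $|\Theta(a+u\circ T-u)|\le2e^{(\theta-\alpha c)n}\|u\|_\alpha$. On the other hand, the function $\varphi_*=\max\{0,\rho-d(\cdot,T^{k_1}y_1)\}$ has Lipschitz norm at most $2$, and $\Theta(\varphi_*)=1$. Now argue as in the proof of Theorem \ref{thm-2}, in the Banach space of Lipschitz functions. Finally let $\alpha$ run through $1,\frac12,\frac13,\dots$.

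(2) Put $p_k=\lfloor k/2\rfloor$. Call two binary words of length $2^k$ equivalent if they have the same prefix and the same suffix of length $p_k$, and every word of length at most $p_k$ occurs equally often in both. The number $N_k$ of classes satisfies $\log N_k=O(k2^{k/2})$. Choose $k_0\geq2$ with
\[
\sum_{k\ge k_0}2^{-k}\log N_k\le\tfrac12\log2 .
\]
Let $W_{k_0-1}$ consist of all words of length $2^{k_0-1}$. For $k\geq k_0$ let $W_k$ be a largest equivalence class in the set of concatenations $W_{k-1}W_{k-1}$. Then $|W_k|\ge|W_{k-1}|^2/N_k$, so $2^{-k}\log|W_k|\ge\frac12\log2$.

Let $X_k$ be the subshift of all shifts of concatenations of words in $W_k$. These subshifts decrease. So $X=\bigcap_kX_k$ has entropy at least $\frac12\log2$. A word of length at most $p_k$ has the same number of occurrences starting in each $W_k$-block of each point of $X$. Hence $X$ is minimal. For the same reason, if $\varphi$ depends on at most $p_k$ consecutive coordinates, then there is a constant $a$ with $|a|\le\|\varphi\|_\infty$ and
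\[
|S_n\varphi-na|\le4\cdot2^k\|\varphi\|_\infty\qquad(n\in\N).
\]

Give $X$ the metric $d(x,y)=32^{-\min\{|i|:\,x_i\ne y_i\}}$. Then $X$ is finite-dimensional and the shift is Lipschitz. A Lipschitz function is a sum $\sum_{j\geq0}\varphi_j$, where $\varphi_j$ depends on the coordinates in $[-j,j]$ and $\|\varphi_j\|_\infty\le C32^{-j}$. Apply the last estimate to $\varphi_j$ with $k=\max(k_0,4j+2)$. The resulting bounds are $O(2^{-j})$, and so they are summable. Thus the function has uniformly bounded Birkhoff sums after a constant is subtracted. By the Gottschalk--Hedlund theorem \cite{GH}, a continuous function with bounded Birkhoff sums on a minimal system equals $u\circ T-u$ for some continuous $u$.
\end{proof}

Our results concern entropy and orbit growth, and they do not classify cohomology-free systems. In particular, we do not know whether $\max_x\|D_xT^n\|$ must grow at most polynomially in Theorem \ref{thm-3}. Also, Corollary \ref{cor-dist} uses the closedness of the range. So our arguments do not decide whether a smooth system with a one-dimensional space of invariant distributions, as studied in \cite{AFK}, can have positive entropy.

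\end{document}
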